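\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb CP}
\newcommand{\RP}{\mathbb RP}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
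\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tors}{Tors}
\title[Cubic Resolvents and Four-Fold Coverings]{Cubic Resolvents and Four-Fold Branched Coverings of the Four-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We compare a four-fold branched covering of $S^4$ with its cubic resolvent,
using a marked double mapping cylinder that classifies both.
The comparison bounds the cup products of degree-one classes in terms of the
intersection form.  We deduce that the symmetric square of a surface of genus
$g\ge3$ is not a simple four-fold covering of $S^4$ branched over a nonsingular
surface, and that an immersed branch surface needs at least $2g-2$ double points.
Thus the fifth sheet in the theorem of Iori and Piergallini is necessary.
We also construct closed oriented smooth four-manifolds that need five sheets
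over a nonsingular surface even when the covering is not required to be simple.
\end{abstract}
\maketitle

\section*{Introduction}

Branched coverings describe a manifold by a codimension-two subset of a sphere and a permutation representation of its complement.
Every closed oriented PL manifold has such a description \cite{Alexander}, and in dimension three a simple three-fold covering branched over a knot suffices \cite{Hilden,Montesinos1974}.
Following work of Montesinos \cite{Montesinos1978}, Piergallini proved that every closed connected oriented PL four-manifold is a simple four-fold covering of $S^4$ branched over a transversely immersed surface \cite{Piergallini}.
Iori and Piergallini removed the double points at the cost of one more sheet: every such manifold is a simple five-fold covering of $S^4$ branched over a locally flat surface \cite{IP}.
They left open whether the fifth sheet is really needed.
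The same gap between degrees four and five recurs in representation theorems over other bases \cite{PZ}.
The known lower bound is that of Berstein and Edmonds, by which the degree of a branched covering of a sphere is at least the rational cup length of the covering manifold \cite{BE}.
It excludes degree three for $T^4$, but it cannot exclude degree four.
We show that the fifth sheet is needed.

Our model adapts a construction of Nosaka \cite{Nosaka}, who encodes a group $G$ with a generating conjugacy class in a double mapping cylinder $Y$, marked by a map $BG\to Y$, and then examines $Y$ rationally and at one prime at a time.
He applies this to quandle homology.
We take $G=\fS_4$ and allow the normal discs of the cylinder to twist, which gives a version of Brand's classifying space for branched coverings \cite{Brand}.
A four-fold covering $M\to S^4$ and its three-fold \emph{cubic resolvent} $N\to S^4$ are then induced by one map $S^4\to Y$.
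Suppose that the covering is simple and that its branch surface is nonsingular.
The rational homology of $Y$ and its coefficient systems at the prime $2$ give, respectively,
\[
 \sigma(N)=\sigma(M),\qquad b_2(N)\le\dim H^2(M;\F_2)
\]
(Corollary~\ref{sig:equal} and Proposition~\ref{two:rank}).
On the other hand, the products of degree-one classes of $M$ reappear in $H^2(N;\R)$ with their intersection form multiplied by $-2$ (Proposition~\ref{cup:transfer}).
The change of sign is the obstruction.

To state it, let $b^\pm(M)$ be the positive and negative indices of the intersection form of $M$, and let $\rho^\pm(M)$ be those of its restriction to the image of $\Lambda^2H^1(M;\R)\to H^2(M;\R)$.
Put $t(M)=\dim\bigl(\Tors H_1(M;\Z)\otimes\F_2\bigr)$ and
\[
 \delta(M)=\max\{\rho^-(M)-b^+(M),\ \rho^+(M)-b^-(M)\}-t(M).
\]
If $\delta(M)>0$, then the branch surface of a simple four-fold covering $M\to S^4$, when transversely immersed, has at least $2\delta(M)+2$ double points (Theorem~\ref{cup:main}).
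This inequality and a variant for arbitrary monodromy lead to the following two theorems.
Here $\Sigma_g$ is the closed oriented surface of genus $g$, and branch surfaces may be disconnected and nonorientable.

\begin{maintheorem}[Symmetric squares]\label{intro:simple}
Let $g\ge3$ and let $\Theta_g=\Sym^2\Sigma_g$.
There is no simple covering $\Theta_g\to S^4$ of degree at most four branched over a locally flat PL surface.
Hence the least degree of a simple covering branched over such a surface is five.
If a simple four-fold covering $\Theta_g\to S^4$ is branched over a transversely immersed surface, then this surface has at least $2g-2$ double points.
\end{maintheorem}

Theorem~\ref{intro:simple} answers the question of Iori and Piergallini.
It also shows that the number of double points in Piergallini's theorem admits no universal bound.
Cusps cannot replace the double points, nor can any other cone singularities over which one sheet is unramified, since Theorem~\ref{cup:main} allows arbitrarily many of them.

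\begin{maintheorem}[Arbitrary monodromy]\label{intro:general}
For every prime $p\ge29$, there is a closed connected oriented smooth four-manifold $M_p$ with
\[
 H_1(M_p;\Z)\cong\Z^{6p},\qquad b_2(M_p)=16p^2,\qquad\sigma(M_p)=-2p^2
\]
that admits no covering of $S^4$ of degree at most four, simple or not, branched over a locally flat PL surface.
\end{maintheorem}

Several ingredients have classical antecedents.
The signature formula that we derive from the model is a case of the formulas of Hirzebruch and Viro \cite{Hirzebruch,Viro}.
The mod-$2$ comparison of a four-fold covering with its resolvent is a four-dimensional analogue of Recillas' trigonal construction for curves \cite{Recillas}.
The use of symmetric functions of the sheets to compute cup products goes back to \cite{BE}.
From \cite{Nosaka} we take the form of the model; none of its theorems is needed in the proofs.
To our knowledge, the resulting inequalities and Theorems~\ref{intro:simple} and~\ref{intro:general} are new.

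Section~\ref{sec:pre} fixes the conventions and describes the resolvent locally.
Section~\ref{sec:model} constructs the model and compares signatures, and Section~\ref{sec:two} compares cohomology at the prime $2$.
Section~\ref{sec:cup} computes the cup products and proves the inequality.
Theorems~\ref{intro:simple} and~\ref{intro:general} are proved in Sections~\ref{sec:sym} and~\ref{sec:general}.

\section{Branched coverings and their resolvents}\label{sec:pre}

Manifolds are compact and oriented, and branched coverings are PL and preserve orientation.
For coverings of $S^4$ the last condition is no restriction, because $S^4$ has an orientation-reversing symmetry.
In dimension four, branch sets are surfaces that are locally flat apart from finitely many \emph{singular points}, where they are cones on links.
Away from the singular points we smooth the base and the branch surface without further comment.
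Betti numbers $b_i$ are rational, and $\fS_d$ is the symmetric group on the letters $1,\ldots,d$.

\subsection{Associated coverings}

Let $f:M\to W$ be a $d$-fold covering of manifolds branched over $B$, and put $G=\fS_d$.
The orderings of the fibers form a principal $G$-bundle over $W\setminus B$.
Let $\widetilde M\to W$ be its completion in the sense of Fox \cite{Fox}.
This is an oriented pseudomanifold, possibly disconnected, on which $G$ acts preserving orientation, with quotient $W$.
The stabilizer $G_x$ of a point over $x\in W$ is the local monodromy group at $x$; it is well defined up to conjugacy.

For a finite $G$-set $S$, let $M(S)\to W$ be the completion of the associated covering of $W\setminus B$.
Its fiber over $x$ is the set of $G_x$-orbits in $S$.
If $S$ is transitive with stabilizer $J$, then $M(S)=\widetilde M/J$.
The set of letters gives $M$ itself.
At a nonsingular point of $B$, the group $G_x$ is generated by the monodromy of a meridian, and $M(S)$ is a manifold over a neighborhood of $x$.
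The cycle type of this monodromy is the \emph{type} of $B$ at $x$.
The covering is \emph{simple} if all meridians act by transpositions.

\begin{definition}\label{pre:split}
Let $d=4$.
A point $x\in W$ is \emph{split} if $G_x$ fixes a letter, that is, if some point of $f^{-1}(x)$ is unramified.
It is a \emph{node} if it is a transverse double point of $B$ whose two meridians act by disjoint transpositions.
\end{definition}

The two meridians at a transverse double point commute, and commuting transpositions are equal or disjoint.
Thus, for a simple four-fold covering with transversely immersed branch surface, every point is split or is a node.

\subsection{The cubic resolvent}

Let $d=4$.
The group $\fS_4$ permutes the three partitions
\[
 \pi_0=\{12|34\},\qquad\pi_1=\{13|24\},\qquad\pi_2=\{14|23\}.
\]
The associated three-fold covering $r:N\to W$ is the \emph{cubic resolvent} of $f$.
Let $N'$ be the covering associated with the six two-element subsets of the letters.
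Sending a subset to the partition containing it gives a map $N'\to N$ of degree two.

\begin{lemma}\label{pre:local}
Let $U$ be a small ball around $x\in W$.
If $x$ is split, then $f^{-1}(U)\cong r^{-1}(U)\sqcup U$ over $U$, and $N'\to N$ is a trivial double covering of $r^{-1}(U)$.
If $x$ is a node, then $r^{-1}(U)$ is the disjoint union of a ball and a cone on $\RP^3$, and $N'\to N$ restricts to the universal covering of this $\RP^3$.
\end{lemma}

\begin{proof}
Suppose that $G_x$ fixes $4$.
A partition is determined by the partner of $4$, so the partitions form a $G_x$-set isomorphic to $\{1,2,3\}$.
The subsets containing $4$ and those not containing $4$ are two copies of this $G_x$-set.
This proves the first assertion.

At a node, take $G_x=\langle(12),(34)\rangle$.
Both generators fix $\pi_0$ and interchange $\pi_1,\pi_2$.
Hence $r^{-1}(\partial U)$ consists of $S^3$ and the double covering of $S^3$ branched over the Hopf link, which is $\RP^3$.
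Each generator acts without fixed points on the four subsets lying over $\pi_1,\pi_2$, and $G_x$ permutes these subsets transitively.
The double covering of $\RP^3$ is therefore unbranched and connected.
\end{proof}

In particular, if $W$ is closed and every point is split or is a node, then $N$ is a rational homology manifold.
Its intersection form is nondegenerate, so $2b^\pm(N)=b_2(N)\pm\sigma(N)$.

\begin{lemma}\label{pre:even}
If $W$ is closed and every point is split or is a node, then the number $\nu$ of nodes is even.
\end{lemma}

\begin{proof}
Removing the open cones on $\RP^3$ from $N$ leaves a compact manifold $N_0$ bounded by $\nu$ copies of $\RP^3$.
By Lemma~\ref{pre:local}, the covering $N'\to N$ defines a class $w\in H^1(N_0;\F_2)$ that is nonzero on each copy.
Hence $\nu\equiv\langle w^3,[\partial N_0]\rangle=0\pmod2$.
\end{proof}

\section{A marked model and the signature of the resolvent}\label{sec:model}

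\subsection{The double mapping cylinder}

Put $G=\fS_d$.
For $h\in G\setminus\{1\}$, let $D_h\to D^2$ be the $d$-fold covering of the unit disc branched at the origin with monodromy $h$.
Let $K_h$ be the group of pairs consisting of an element of $O(2)$ and a lift of it to $D_h$.
Since $h$ is conjugate to $h^{-1}$, there is an extension of compact Lie groups
\begin{equation}\label{mod:extension}
 1\longrightarrow H\longrightarrow K_h\longrightarrow O(2)\longrightarrow1,\qquad H=C_G(h).
\end{equation}
The stabilizer $K_h^0$ of $1\in\partial D^2$ permutes the fiber over $1$, which gives a homomorphism $K_h^0\to G$.
With $h$ running through representatives of the nontrivial conjugacy classes, define
\begin{equation}\label{mod:Y}
 Y_d=\hocolim\Bigl[BG\longleftarrow\coprod_hBK_h^0\longrightarrow\coprod_hBK_h\Bigr],
 \qquad j:BG\longrightarrow Y_d.
\end{equation}
Because $K_h/K_h^0=\partial D^2$, the mapping cylinder of $BK_h^0\to BK_h$ is the disc bundle $EK_h\times_{K_h}D^2$.
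We call its zero section a \emph{core} of $Y_d$.

\begin{remark}
Over $BH$ this disc bundle is trivial, with boundary $B(H\times\Z)$.
Keeping only this part of one cylinder gives the space $\hocolim[BG\leftarrow B(H\times\Z)\to BH]$ of \cite[Section~2]{Nosaka}, up to an automorphism of $H\times\Z$.
That space corresponds to normally framed branch sets.
We need the extension by $O(2)$ because our branch surfaces have nonzero normal Euler numbers.
\end{remark}

The next statement is the usual classifying property; compare \cite{Brand}.

\begin{proposition}\label{mod:classify}
There is a $d$-fold branched covering of $Y_d$ with the following properties.
Its pullback along a map from a smooth manifold $W$ that is transverse to the cores is a covering branched over a smooth submanifold.
Conversely, every $d$-fold covering of $W$ branched over a properly embedded smooth submanifold of codimension two arises in this way.
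\end{proposition}

\begin{proof}
Take the universal $d$-sheeted covering over $BG$, and take $EK_h\times_{K_h}D_h$ over the disc bundle of $h$.
They agree over $BK_h^0$ by the definition of $K_h^0\to G$, and the first property is then clear.

For the converse, choose an orthogonal tubular neighborhood of the part $B_h$ of the branch set with monodromy conjugate to $h$.
The isometries from $D^2$ to the normal discs, together with their lifts from $D_h$ to the covering, form a principal $K_h$-bundle over $B_h$.
Its classifying map is covered by a map of disc bundles that induces the given covering over the neighborhood.
On the boundary of the neighborhood, the composite to $BG$ classifies the restriction of the unbranched covering of the exterior.
It therefore extends to a classifying map on the exterior.
\end{proof}

By relative transversality, an oriented bordism over $Y_d$ induces a bordism of branched coverings, and hence an oriented bordism of each associated covering $M(S)$.

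\begin{lemma}\label{mod:rational}
For every $d$, we have $\Omega_3^{SO}(Y_d)\otimes\Q=0$.
The vector space $\Omega_4^{SO}(Y_4)\otimes\Q$ has dimension five.
\end{lemma}

\begin{proof}
The space $BG$ is rationally acyclic, and the cofiber of the marking $j$ is the wedge of the Thom spaces of the disc bundles.
Since $H$ is finite, \eqref{mod:extension} and the Thom isomorphism give
\[
 \widetilde H_n(Y_d;\Q)\cong\bigoplus_hH_{n-2}(BO(2);\Q^w),
\]
where $\Q^w$ is the orientation system.
The group $H_i(BO(2);\Q^w)$ is the part of $H_i(\CP^\infty;\Q)$ on which complex conjugation acts by $-1$.
It is $\Q$ for $i\equiv2\pmod4$ and zero otherwise.
Thus $H_n(Y_d;\Q)=0$ for $1\le n\le3$, and $H_4(Y_4;\Q)\cong\Q^4$, since $\fS_4$ has four nontrivial conjugacy classes.
Now use $\Omega_*^{SO}(Y_d)\otimes\Q\cong H_*(Y_d;\Q)\otimes\Omega_*^{SO}$.
\end{proof}

\subsection{The signature defect}

For a four-fold covering of a four-manifold $W$, possibly with boundary, branched over a nonsingular surface, put
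\[
 \Delta(W)=\sigma(M)-\sigma(N)-\sigma(W).
\]
If $W$ is closed, let $e_\lambda$ be the sum of the normal Euler numbers of the components of $B$ of type $\lambda$, where $\lambda$ is $(2)$, $(3)$, $(2,2)$, or $(4)$.

\begin{theorem}[Signature defect]\label{sig:defect}
If $W$ is closed and $B$ is nonsingular, then
\begin{equation}\label{sig:formula}
 \Delta(W)=-e_{(2,2)}-\tfrac34e_{(4)}.
\end{equation}
\end{theorem}

\begin{proof}
The quantities $\Delta$, $\sigma(W)$, and $e_\lambda$ are homomorphisms on $\Omega_4^{SO}(Y_4)$.
Let $C\subset\CP^2$ be a smooth curve of degree $12$, so that $H_1(\CP^2\setminus C;\Z)=\Z/12$.
For each type $\lambda$, send the meridian to a permutation $h$ of that type.
The resulting covering has $e_\lambda=144$, and its other three Euler numbers vanish.
These four coverings and the trivial covering of $\CP^2$ are therefore linearly independent.
By Lemma~\ref{mod:rational} they form a rational basis, and it suffices to check \eqref{sig:formula} on them.

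Both sides vanish on the trivial covering.
In the other cases, $M(S)$ is a disjoint union of cyclic coverings, one for each cycle of $h$ on $S$.
The $k$-fold cyclic covering has signature $k-\frac{k^2-1}{3k}\,C\cdot C$ \cite{Hirzebruch}.
The cycle lengths and the resulting defects are as follows.
\begin{center}
\begin{tabular}{lcccc}
\toprule
type of $h$&$(2)$&$(3)$&$(2,2)$&$(4)$\\
\midrule
cycles on the letters&$2,1,1$&$3,1$&$2,2$&$4$\\
cycles on the partitions&$2,1$&$3$&$1,1,1$&$2,1$\\
$-\Delta/(C\cdot C)$&$0$&$0$&$1$&$\frac54-\frac12$\\
\bottomrule
\end{tabular}
\end{center}
This agrees with \eqref{sig:formula}.
\end{proof}

The model also allows us to admit singular points.

\begin{corollary}\label{sig:equal}
Let $M\to S^4$ be a four-fold covering for which every point is split or is a node.
Then $\sigma(N)=\sigma(M)$.
\end{corollary}

\begin{proof}
Let $W_0$ be the complement in $S^4$ of small open balls around the singular points.
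The branch surface in $W_0$ has only the types $(2)$ and $(3)$.
By Lemma~\ref{pre:local}, the parts removed from $M$ and $N$ are cones on rational homology spheres.
Hence $\Delta(W_0)=\sigma(M)-\sigma(N)$.

Near a node, choose coordinates in which $B=\{z_1z_2=0\}$.
The map $(z_1,z_2)\mapsto(\bar z_1,z_2)$ reverses orientation and preserves $B$.
It also preserves the monodromy, because the meridians act by involutions.
Use this map to glue two equally oriented copies of $W_0$, with their coverings, along the spheres surrounding the nodes.
The result $W_1$ has $\Delta(W_1)=2\Delta(W_0)$ by Novikov additivity.

Each component of $\partial W_1$ surrounds a split point.
Thus the covering of $\partial W_1$ is the disjoint union of a three-fold covering and a trivial sheet.
By Proposition~\ref{mod:classify} and Lemma~\ref{mod:rational}, for some $m\ge1$ the union of $m$ copies of this three-fold covering bounds a three-fold covering of a manifold $W_2$ with nonsingular branch surface.
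Add a trivial sheet over $W_2$.
The resolvent is then the three-fold covering itself, so $\Delta(W_2)=0$, and again only the types $(2)$ and $(3)$ occur.
Theorem~\ref{sig:defect}, applied to the closed manifold $mW_1\cup(-W_2)$, gives $2m\Delta(W_0)=0$.
\end{proof}

\section{Coefficient systems at the prime two}\label{sec:two}

From now on, $f:M\to S^4$ is a four-fold covering with $M$ connected, and $G=\fS_4$.
Let $F\subset S^4$ be the closed set of points that are not split.

An $\F_2G$-module $A$ defines a coefficient system on $Y_4$ with value $A$ on $BG$ and value $A^h$ on the core $BK_h$.
We use the corresponding sheaf on $S^4$, which also makes sense at singular points.
Namely, the sections of $\cS(A)$ over an open set are the locally constant $G$-equivariant maps from its preimage in $\widetilde M$ to $A$.
The functor $\cS$ is left exact, and the stalk of $\cS(A)$ at $x$ is $A^{G_x}$.
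If $A$ is the module of functions on a $G$-set $S$, then $\cS(A)$ is the direct image of the constant sheaf under the finite map $M(S)\to S^4$.
In this case,
\begin{equation}\label{two:direct-image}
 H^*(S^4;\cS(A))\cong H^*(M(S);\F_2).
\end{equation}
We omit $S^4$ from the notation for sheaf cohomology.

Let $P$ and $Q$ be the modules of $\F_2$-valued functions on the letters and on the partitions, and let $P_0$ and $Q_0$ be the submodules of functions with sum zero.
Since there are three partitions, $Q=\F_2\oplus Q_0$, and so
\begin{equation}\label{two:N}
 H^i(N;\F_2)\cong H^i(S^4;\F_2)\oplus H^i(\cS(Q_0)).
\end{equation}
There are exact sequences of $G$-modules
\begin{equation}\label{two:modules}
 0\to P_0\to P\xrightarrow{\ \varepsilon\ }\F_2\to0,\qquad
 0\to\F_2\to P_0\xrightarrow{\ \kappa\ }Q_0\to0,
\end{equation}
where $\varepsilon$ is the sum and $\kappa(v)(\{ab|cd\})=v_a+v_b$.
We write a function on the partitions as the triple of its values at $\pi_0,\pi_1,\pi_2$.

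\begin{lemma}\label{two:stalks}
The map $\varepsilon:P^{G_x}\to\F_2$ is surjective if $x$ is split and is zero otherwise.
If $x$ is split, then $\kappa(P_0^{G_x})=Q_0^{G_x}$.
At a node and at nonsingular points of types $(2,2)$ and $(4)$, these two spaces are, respectively,
\begin{center}
\begin{tabular}{ccc}
\toprule
$G_x$&$\kappa(P_0^{G_x})$&$Q_0^{G_x}$\\
\midrule
$\langle(12),(34)\rangle$&$\langle(0,1,1)\rangle$&$\langle(0,1,1)\rangle$\\
$\langle(12)(34)\rangle$&$\langle(0,1,1)\rangle$&$Q_0$\\
$\langle(1324)\rangle$&$0$&$\langle(0,1,1)\rangle$\\
\bottomrule
\end{tabular}
\end{center}
\end{lemma}

\begin{proof}
The space $P^{G_x}$ is spanned by the indicator functions of the orbits.
A group acting on four letters has an orbit of odd size exactly when it fixes a letter, which proves the first assertion.
If $G_x$ fixes $4$, then $\{v\in P_0:v_4=0\}$ is a $G_x$-invariant complement to the constants, and $\kappa$ maps it isomorphically onto $Q_0$.

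In the first two rows, $P_0^{G_x}$ is spanned by $(1,1,0,0)$ and $(0,0,1,1)$, both of which map to $(0,1,1)$.
In the last row it consists of the constants.
The first and last groups fix $\pi_0$ and interchange $\pi_1,\pi_2$, whereas $(12)(34)$ fixes all three partitions.
\end{proof}

Let $\cL\subset\cS(Q_0)$ be the image of the sheaf map $\kappa:\cS(P_0)\to\cS(Q_0)$.

\begin{lemma}\label{two:sequence}
For $i=1,2$, there is an exact sequence
\[
 H^{i-1}(S^4,F;\F_2)\longrightarrow H^i(\cL)\longrightarrow H^i(M;\F_2).
\]
\end{lemma}

\begin{proof}
The kernel of $\cS(P_0)\to\cL$ is the constant sheaf $\F_2$, whose cohomology vanishes in degrees $1,2,3$.
Thus $H^i(\cS(P_0))\cong H^i(\cL)$ for $i=1,2$.
By Lemma~\ref{two:stalks}, the quotient $\cS(P)/\cS(P_0)$ is the extension by zero of the constant sheaf on $S^4\setminus F$, whose cohomology is $H^*(S^4,F;\F_2)$.
The long exact sequence and \eqref{two:direct-image} complete the proof.
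\end{proof}

\begin{proposition}\label{two:rank}
If every point of $S^4$ is split apart from $\nu$ nodes, then
\[
 b_2(N)\le\dim H^2(M;\F_2)+\max\{\nu-1,0\}.
\]
\end{proposition}

\begin{proof}
Lemma~\ref{two:stalks} gives $\cL=\cS(Q_0)$, so $b_2(N)\le\dim H^2(N;\F_2)=\dim H^2(\cL)$ by \eqref{two:N}.
The set $F$ consists of $\nu$ points, and hence $\dim H^1(S^4,F;\F_2)=\max\{\nu-1,0\}$.
Apply Lemma~\ref{two:sequence} with $i=2$.
\end{proof}

\section{From cup products to the number of nodes}\label{sec:cup}

The first result of this section holds for any monodromy.

\begin{proposition}[Reversal of the cup-product form]\label{cup:transfer}
There is a linear map $z:\Lambda^2H^1(M;\R)\to H^2(N;\R)$ such that
\begin{equation}\label{cup:formula}
 \bigl\langle z(x_1\wedge x_2)\,z(x_3\wedge x_4),[N]\bigr\rangle
 =-2\,\langle x_1x_2x_3x_4,[M]\rangle.
\end{equation}
Consequently, $b^+(N)\ge\rho^-(M)$ and $b^-(N)\ge\rho^+(M)$.
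\end{proposition}

\begin{proof}
For a subgroup $J\subset G$, pullback identifies $H^*(\widetilde M/J;\R)$ with $H^*(\widetilde M;\R)^J$.
The four letters give maps $\widetilde M\to M$ of degree $6$, which are permuted by $G$.
Write $x^{(1)},\ldots,x^{(4)}$ for the pullbacks of $x\in H^1(M;\R)$.
Invariant classes come from $S^4$, and therefore vanish in degrees one and two.
Thus
\begin{equation}\label{cup:traces}
 \sum_{a=1}^4x^{(a)}=0,\qquad\sum_{a=1}^4x^{(a)}x'^{(a)}=0
 \qquad(x,x'\in H^1(M;\R)).
\end{equation}
Put $y(x)=x^{(1)}+x^{(2)}=-x^{(3)}-x^{(4)}$.
An element of the stabilizer of $\pi_0$ multiplies $y(x)$ by a sign that does not depend on $x$.
Hence $y(x)y(x')$ is the pullback of a unique class $z(x\wedge x')\in H^2(N;\R)$.

Put $c=\langle x_1x_2x_3x_4,[M]\rangle$ and
\[
 \Phi(a_1,a_2,a_3,a_4)=\bigl\langle x_1^{(a_1)}x_2^{(a_2)}x_3^{(a_3)}x_4^{(a_4)},[\widetilde M]\bigr\rangle.
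\]
The function $\Phi$ is invariant under the diagonal action of $G$, and $\Phi(a,a,a,a)=6c$.
Choose one position or two positions, fill them with a letter $b$, and fill the others with a fixed letter $a$.
By \eqref{cup:traces}, the sum of the resulting values over all $b$ is zero; moving the two chosen factors next to each other introduces a sign independent of $b$.
The three terms with $b\ne a$ are equal by invariance, so each is $-2c$.
Every nonconstant tuple in $\{1,2\}^4$ is of this form.
It follows that
\[
 \bigl\langle y(x_1)y(x_2)y(x_3)y(x_4),[\widetilde M]\bigr\rangle
 =2\cdot6c+14\cdot(-2c)=-16c.
\]
Since $\widetilde M\to N$ has degree $8$, this is \eqref{cup:formula}.

The form $(\omega,\omega')\mapsto\langle\omega\omega',[M]\rangle$ on $\Lambda^2H^1(M;\R)$ has indices $\rho^\pm(M)$.
By \eqref{cup:formula}, $z$ maps a negative definite subspace injectively onto a positive definite one, and vice versa.
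\end{proof}

\begin{theorem}[The obstruction]\label{cup:main}
Let $M$ be a closed connected oriented PL four-manifold.
Let $M\to S^4$ be a four-fold covering, branched over a surface with finitely many cone singularities, for which every point is split apart from $\nu$ nodes.
If $\delta(M)>0$, then
\[
 \nu\ge2\delta(M)+2.
\]
In particular, a simple four-fold covering of $S^4$ branched over a nonsingular surface satisfies
\begin{equation}\label{cup:inequalities}
 \rho^-(M)\le b^+(M)+t(M),\qquad\rho^+(M)\le b^-(M)+t(M).
\end{equation}
\end{theorem}

\begin{proof}
Poincar\'e duality and the universal coefficient theorem give $\dim H^2(M;\F_2)=b_2(M)+2t(M)$.
By Proposition~\ref{cup:transfer}, Proposition~\ref{two:rank}, and Corollary~\ref{sig:equal},
\begin{align*}
 2\rho^\mp(M)\le2b^\pm(N)&=b_2(N)\pm\sigma(N)\\
 &\le b_2(M)+2t(M)+\max\{\nu-1,0\}\pm\sigma(M)\\
 &=2b^\pm(M)+2t(M)+\max\{\nu-1,0\}.
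\end{align*}
Thus $2\delta(M)\le\max\{\nu-1,0\}$.
For $\nu=0$ this is \eqref{cup:inequalities}.
If $\delta(M)>0$, it gives $\nu\ge2\delta(M)+1$, and $\nu$ is even by Lemma~\ref{pre:even}.
\end{proof}

\section{Symmetric squares of surfaces}\label{sec:sym}

A complex structure on $\Sigma_g$ makes $\Theta_g=(\Sigma_g\times\Sigma_g)/\fS_2$ a smooth complex surface.
Its integral homology is torsion-free, with $H_1(\Theta_g;\Z)\cong\Z^{2g}$ \cite{Macdonald}.
The cohomology ring is also determined in \cite{Macdonald}; we compute the indices that we need.

\begin{lemma}\label{sym:indices}
For $g\ge2$,
\[
 b^+(\Theta_g)=\rho^+(\Theta_g)=g^2-g+1,\qquad
 b^-(\Theta_g)=g^2,\qquad\rho^-(\Theta_g)=g^2-1.
\]
Hence $\delta(\Theta_g)=g-2$.
\end{lemma}

\begin{proof}
Identify $H^*(\Theta_g;\R)$ with the invariant part of $H^*(\Sigma_g\times\Sigma_g;\R)$.
Evaluation on $\Theta_g$ is half of evaluation on the product.
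Let $u$ be the orientation class of $\Sigma_g$, and write $\alpha\beta=(\alpha,\beta)u$ for $\alpha,\beta\in H^1(\Sigma_g;\R)$.
Then $H^1(\Theta_g;\R)$ consists of the classes $\xi_\alpha=\alpha\times1+1\times\alpha$, and $H^2(\Theta_g;\R)$ is spanned by
\[
 \eta=u\times1+1\times u,\qquad[\alpha,\beta]=\alpha\times\beta-\beta\times\alpha.
\]
Multiplication gives $\xi_\alpha\xi_\beta=(\alpha,\beta)\eta+[\alpha,\beta]$ and
\[
 \eta\cdot\eta=1,\qquad\eta\cdot[\alpha,\beta]=0,\qquad
 [\alpha,\beta]\cdot[\alpha',\beta']=(\alpha,\beta')(\beta,\alpha')-(\alpha,\alpha')(\beta,\beta').
\]
Choose a symplectic basis $\alpha_i,\beta_i$.
For $i<j$, the pairs $[\alpha_i,\alpha_j],[\beta_i,\beta_j]$ and $[\alpha_i,\beta_j],[\beta_i,\alpha_j]$ span mutually orthogonal hyperbolic planes.
There are $g(g-1)$ of these planes, and all lie in the span of the products $\xi_\alpha\xi_\beta$.
Their orthogonal complement has the orthogonal basis $\eta,\zeta_1,\ldots,\zeta_g$, where $\zeta_i=[\alpha_i,\beta_i]$ and $\zeta_i\cdot\zeta_i=-1$.
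This gives $b^\pm$.

The remaining products are the classes $\eta+\zeta_i$.
Their Gram matrix has zeros on the diagonal and ones elsewhere.
Its eigenvalues are $g-1$, with multiplicity one, and $-1$, with multiplicity $g-1$.
This gives $\rho^\pm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:simple}]
By Lemma~\ref{sym:indices}, some product of four degree-one classes of $\Theta_g$ is nonzero.
The Berstein--Edmonds bound \cite{BE} therefore excludes degrees at most three.
For a simple four-fold covering with transversely immersed branch surface, every point is split or is a node.
Since $\delta(\Theta_g)=g-2>0$, Theorem~\ref{cup:main} gives at least $2g-2$ nodes.
In particular, the branch surface is not embedded.
A simple five-fold covering with locally flat branch surface exists by \cite{IP}.
\end{proof}

For $g=3$, the contradiction reads as follows.
Without nodes, the resolvent would satisfy $\sigma(N)=-2$ and $b_2(N)\le16$, and hence $b^+(N)\le7$.
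The cup products force $b^+(N)\ge8$.

\begin{example}[Connected sums]\label{sym:sums}
The invariants $b^\pm$, $\rho^\pm$, and $t$ are additive under connected sum.
Thus, for any closed connected oriented PL four-manifold $X$,
\[
 \delta(X\#\Theta_g)\ge g-2-b^+(X)-t(X).
\]
Consequently, every $X$ is a connected summand of a manifold that violates \eqref{cup:inequalities}.
All blow-ups $\Theta_3\#k\overline{\CP}{}^2$ violate it, and so does $\Theta_g\#k(S^2\times S^2)$ for $k<g-2$.
\end{example}

\begin{remark}\label{sym:limits}
The number $\delta(M)$ is a homotopy invariant, so the obstruction does not depend on the smooth structure.
It cannot be positive when $\sigma(M)=0$, since then $\rho^\mp\le b^\mp=b^\pm$.
Nor can it be positive when $b_1(M)\le5$: an alternating four-form in at most five variables is zero or decomposable, and so $\rho^+=\rho^-$.
Thus $\Theta_3$ has the smallest first Betti number to which Theorem~\ref{cup:main} applies.
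We do not decide whether $T^4$ needs five sheets, or whether the bound $2g-2$ is attained.
\end{remark}

\section{Coverings with arbitrary monodromy}\label{sec:general}

In this section, $B\subset S^4$ is nonsingular, but its components may have any type.
The set $F$ of points that are not split is then the union $F_{22}\sqcup F_4$ of the components of types $(2,2)$ and $(4)$.
The resolvent $N$ is a closed manifold with at most three components.
Put
\[
 s=b_0(F),\qquad\ell=\dim H^1(F;\F_2),\qquad m_i=\dim H^i(M;\F_2).
\]
The signatures of $M$ and $N$ may now differ, by an amount controlled by $\ell$.
We show that a large value of $\ell$ forces $b_2(N)$ to be small.

\subsection{An isotropic restriction map}

Over $F_{22}$ the map $r$ is unbranched, and the partition formed by the two cycles of the meridian defines a section.
Write $r^{-1}(F_{22})=A\sqcup A'$, where $A$ is the image of this section.
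Over $F_4$, write $r^{-1}(F_4)=R\sqcup R'$, where $R$ consists of the ramified points and $R'$ of the unramified points.
Then $r$ maps $\widehat F=A\sqcup R$ homeomorphically onto $F$.

Restriction of functions to $\widehat F$ defines a map from $\cS(Q_0)\subset r_*\F_2$ to the constant sheaf on $F$.
In the notation of Lemma~\ref{two:stalks}, it is evaluation at $\pi_0$ in the second row and at $\pi_1$ in the third.
That lemma therefore gives an exact sequence
\begin{equation}\label{gen:sequence}
 0\longrightarrow\cL\longrightarrow\cS(Q_0)\longrightarrow(\F_2)_F\longrightarrow0.
\end{equation}

\begin{lemma}\label{gen:isotropic}
The image of $H^1(\cS(Q_0))\to H^1(F;\F_2)$ has dimension at most $\ell/2$.
\end{lemma}

\begin{proof}
By \eqref{two:N}, this map is the restriction $H^1(N;\F_2)\to H^1(\widehat F;\F_2)$.
We show that its image is isotropic for the nondegenerate intersection form of $\widehat F$.

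Since $[F_{22}]=0$ in $H_2(S^4;\F_2)$ and $r$ is unbranched near $F_{22}$, we have $[A]+[A']=0$ in $H_2(N;\F_2)$.
Next consider the double covering $N'\to N$.
It is unbranched over split points by Lemma~\ref{pre:local}.
The permutation $(12)(34)$ fixes $\{1,2\}$ and $\{3,4\}$, and interchanges the two halves of $\pi_1$ and of $\pi_2$.
The permutation $(1324)$ interchanges $\{1,2\}$ and $\{3,4\}$, and permutes the other four subsets cyclically.
Hence the branch locus of $N'\to N$ is $A'\sqcup R\sqcup R'$.
The branch locus of a double covering is null-homologous modulo $2$, so $[A']+[R]+[R']=0$.
Adding the two relations gives
\[
 [\widehat F]=[R']\in H_2(N;\F_2).
\]
By the third row of Lemma~\ref{two:stalks}, every section of $\cS(Q_0)$ vanishes on $R'$.
Thus every class in $H^1(N;\F_2)=H^1(\cS(Q_0))$ restricts to zero on $R'$.
For two such classes $v,v'$, we obtain $\langle vv',[\widehat F]\rangle=\langle vv',[R']\rangle=0$.
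\end{proof}

\begin{proposition}\label{gen:estimates}
We have
\[
 s\le m_1+3,\qquad b_2(N)\le m_2+2s-\ell,\qquad|\sigma(N)-\sigma(M)|\le2\ell.
\]
\end{proposition}

\begin{proof}
Lemma~\ref{two:sequence} with $i=1$ gives $\dim H^1(\cL)\le m_1+1$, and \eqref{two:N} gives $\dim H^0(\cS(Q_0))=b_0(N)-1\le2$.
From \eqref{gen:sequence} we obtain the exact sequence
\[
 H^0(\cS(Q_0))\to H^0(F;\F_2)\to H^1(\cL)\to H^1(N;\F_2)\to H^1(F;\F_2).
\]
Its second map has rank at least $s-b_0(N)+1$, which proves the first estimate.
Together with Lemma~\ref{gen:isotropic}, the sequence also gives
\begin{equation}\label{gen:b1}
 b_1(N)\le(m_1+1)-(s-b_0(N)+1)+\tfrac12\ell=m_1-s+b_0(N)+\tfrac12\ell.
\end{equation}

A component $B_0$ of $B$ whose meridian has $k$ cycles on $S$ contributes $-(|S|-k)\chi(B_0)$ to $\chi(M(S))-2|S|$.
For the types $(2),(3),(2,2),(4)$, the numbers $|S|-k$ are $1,2,2,3$ on the letters and $1,2,0,1$ on the partitions.
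Since $\chi(M)=2-2m_1+m_2$ and $\chi(F)=2s-\ell$,
\[
 \chi(N)=\chi(M)-2+2\chi(F)=m_2-2m_1+4s-2\ell.
\]
Substituting this and \eqref{gen:b1} into $b_2(N)=\chi(N)-2b_0(N)+2b_1(N)$ gives the second estimate.

A closed connected surface $B_0$ smoothly embedded in $S^4$ has normal Euler number of absolute value at most $2\dim H^1(B_0;\F_2)$.
This number is zero for orientable surfaces, and the nonorientable case is Massey's theorem \cite{Massey}.
The last estimate now follows from Theorem~\ref{sig:defect}.
\end{proof}

\begin{theorem}\label{gen:main}
If a closed connected oriented PL four-manifold $M$ is a four-fold covering of $S^4$ branched over a nonsingular surface, then
\begin{equation}\label{gen:inequality}
 3\rho^-(M)+\rho^+(M)\le2m_2+\sigma(M)+4m_1+12.
\end{equation}
\end{theorem}

\begin{proof}
Propositions~\ref{cup:transfer} and~\ref{gen:estimates} give
\begin{align*}
 3\rho^-(M)+\rho^+(M)&\le3b^+(N)+b^-(N)=2b_2(N)+\sigma(N)\\
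 &\le2(m_2+2s-\ell)+\sigma(M)+2\ell.
\end{align*}
The terms in $\ell$ cancel, and $4s\le4m_1+12$.
\end{proof}

\subsection{Many cup products from few classes}

The manifolds $\Theta_g$ satisfy \eqref{gen:inequality}, because of the term $4m_1$, and we do not decide whether they admit nonsimple four-fold coverings with nonsingular branch surface.
To violate the inequality, we form a large connected sum and then reduce its first Betti number without losing any cup products.

\begin{proof}[Proof of Theorem~\ref{intro:general}]
Let $X$ be the connected sum of $p^2$ copies of $\Theta_3$, indexed by $(a,b)\in\F_p^2$.
By Lemma~\ref{sym:indices},
\[
 b_2(X)=16p^2,\qquad\sigma(X)=-2p^2,\qquad\rho^+(X)=7p^2,\qquad\rho^-(X)=8p^2.
\]
Let $\xi_1^{a,b},\ldots,\xi_6^{a,b}$ be a basis of the first integral cohomology of the copy $(a,b)$.
For $1\le i\le6$ and $c\in\F_p$, put
\[
 v_{i,c}=\sum_{a+ib=c}\xi_i^{a,b}\in H^1(X;\Z).
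\]
These sums involve disjoint sets of basis elements, so they span a direct summand $V$ of rank $6p$.
For $i\ne j$, the equations $a+ib=c$ and $a+jb=c'$ have exactly one solution $(a,b)$.
Products of degree-one classes from different summands vanish, and hence $v_{i,c}v_{j,c'}=\xi_i^{a,b}\xi_j^{a,b}$.
Every pair $(a,b)$ occurs in this way.
Thus $\Lambda^2V\otimes\R$ and $\Lambda^2H^1(X;\R)$ have the same image in $H^2(X;\R)$.

The annihilator of $V$ is a direct summand of the free abelian group $H_1(X;\Z)$.
Represent a basis of it by disjoint embedded circles, and let $M_p$ be obtained by surgery on these circles, with any framings.
Then $H_1(M_p;\Z)\cong\Z^{6p}$.
Each surgery lowers $b_1$ by one and raises the Euler characteristic by two, so $b_2(M_p)=b_2(X)$.
The trace $T$ of the surgeries is an oriented bordism, so $\sigma(M_p)=\sigma(X)$.
It is obtained from $X$ by attaching $2$-handles and from $M_p$ by attaching $3$-handles.
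Restriction therefore gives isomorphisms
\[
 V\xleftarrow{\ \cong\ }H^1(T;\Z)\xrightarrow{\ \cong\ }H^1(M_p;\Z).
\]
A product of four classes of $T$ takes the same value on $[X]$ and $[M_p]$.
It follows that $\rho^\pm(M_p)=\rho^\pm(X)$.

The homology of $M_p$ is torsion-free, so $m_1=6p$ and $m_2=16p^2$.
For $M_p$, inequality \eqref{gen:inequality} would read
\[
 31p^2\le30p^2+24p+12,
\]
which fails for $p\ge29$.
This excludes degree four.
Since $M_p$ has rational cup length four, smaller degrees are excluded by \cite{BE}.
\end{proof}

\end{document}
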